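# The isoperimetric inequality for quermassintegrals of arbitrary k-convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among all $k$-convex domains of given volume in $\mathbb R^{n+1}$, balls uniquely minimize $\int\sigma_k$, for $1\le k\le n-1$. Trudinger stated this inequality in 1994, but his proof was incomplete. We derive it from a chain of sharp Alexandrov–Fenchel inequalities for enclosing domains, which extends Huisken's Minkowski inequality from $k=1$ to every $k$. We also prove all the quermassintegral inequalities up to order $k$ for $k$-convex domains that fill at least $1/e$ of a spherical container. Finally, we prove Minkowski's inequality for all 2-convex domains when $n\ge3$.

## 1. Introduction

Let $n\ge2$. A *domain* is a nonempty bounded open set with smooth boundary, not necessarily connected. Let $\nu$ be its outer normal and $\kappa$ its vector of principal curvatures. Write $\sigma_j$ for the $j$-th elementary symmetric function of $\kappa$, and $H=\sigma_1$.

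Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. A domain is *$k$-convex* if $\kappa\in\overline{\Gamma_k}$ everywhere, and *strictly $k$-convex* if $\kappa\in\Gamma_k$ everywhere. Every domain is 0-convex. Put $\sigma_0^+=1$, and let $\sigma_k^+$ equal $\sigma_k$ on $\Gamma_k$ and $0$ elsewhere. This function is continuous, and it equals $\sigma_k$ on $k$-convex domains.

For a domain $\Omega\subset\mathbb R^{n+1}$ and $0\le j\le n-1$, set
$$c_j=\binom nj|S^n|,\qquad r_j(\Omega)=\Big(\frac1{c_j}\int_{\partial\Omega}\sigma_j^+\Big)^{\frac1{n-j}},\qquad r_{-1}(\Omega)=\Big(\frac{|\Omega|}{|B^{n+1}|}\Big)^{\frac1{n+1}}.$$
For a ball, all these numbers equal the radius. The Alexandrov–Fenchel quermassintegral inequalities say that convex domains satisfy
$$r_l\le r_k\qquad(-1\le l<k\le n-1).\tag{1}$$

The case $r_0\le r_1$ is Minkowski's inequality. Its validity beyond convexity matters for bending energies. Röger and Rupp [RR, §5.2] prove that spheres minimize the confined Helfrich energy at given area, but for negative spontaneous curvature they have to assume a Minkowski inequality. The underlying conjecture is that (1) holds for every $k$-convex domain.

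### Previous results

Trudinger [Tr] stated (1) for all $k$-convex domains, but his argument is incomplete; see [GL]. The following cases are known.

* **Special shapes.** Guan and Li [GL] proved (1) for star-shaped $k$-convex domains. There are extensions to spiral-star-shaped domains [Li] and to a class of axisymmetric ones [SW]. For nearly spherical domains see [Gl, VW].
* **One more degree of convexity.** For $(k+1)$-convex domains, Chang and Wang [CW1] proved (1) with a non-sharp constant. Under the same hypothesis, the sharp case $l=-1$ is due to Chang and Wang [CW2] for $k\le2$, and to Qiu [Q] in general.
* **The case $k=1$.** Huisken proved $r_0\le r_1$ for outward minimizing domains, using weak inverse mean curvature flow [HI]. Agostiniani, Fogagnolo and Mazzieri [AFM] bounded $\int|H|$ sharply from below by the least enclosing area, and hence by the volume, for every domain.
* **Surfaces and the top pair.** In $\mathbb R^3$, Minkowski's inequality with $|H|$ was recently proved for all embedded surfaces [LL2, FM, LW]. Li and Li [LL1] proved $r_{n-2}\le r_{n-1}$ for strictly $(n-1)$-convex domains bounded by a diffeomorphic sphere.

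The recent preprint [WY] studies higher-order Minkowski inequalities through Hessian potentials. I have not been able to compare its statements with those below.

### New results

Define the *outer radii*
$$r_j^*(\Omega)=\inf\{r_j(U):\ U\supset\overline\Omega\text{ is a $j$-convex domain}\}.$$

**Theorem A.** *For every domain $\Omega\subset\mathbb R^{n+1}$ and every $1\le k\le n-1$,*
$$r_{-1}(\Omega)\le r_0^*(\Omega)\le r_1^*(\Omega)\le\dots\le r_{k-1}^*(\Omega)\le r_k(\Omega).$$
*In particular, every $k$-convex domain satisfies*
$$\int_{\partial\Omega}\sigma_k\ \ge\ \binom nk|S^n|\Big(\frac{|\Omega|}{|B^{n+1}|}\Big)^{\frac{n-k}{n+1}},$$
*with equality only for balls. More precisely, $r_k\ge(1+c(n)\alpha(\Omega)^2)\,r_{-1}$ with $c(n)>0$, where $\alpha$ is the Fraenkel asymmetry.*

This settles the case $l=-1$ of the conjecture for all $k$ and $n$. It also gives (1) whenever $r_l^*\ge r_l$. For example, $r_0\le r_k$ holds for every outward minimizing $k$-convex domain. To my knowledge, Theorem A is new for every $k\ge2$.

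**Theorem B.** *Suppose that $\Omega$ lies in a ball $B_R$ and that $|\Omega|\ge|B_R|/e$.*

1. *If $\Omega$ is $k$-convex, with $1\le k\le n-1$, then $r_{-1}\le r_0\le\dots\le r_k$. Equality at any step holds only for balls.*
2. *With no curvature assumption, $\int_{\partial\Omega}|H|\ge n|S^n|^{1/n}|\partial\Omega|^{(n-1)/n}$.*

**Theorem C.** *If $n\ge3$, every domain in $\mathbb R^{n+1}$ satisfies*
$$\int_{\partial\Omega}\max\{|H|,|\kappa_1|,\dots,|\kappa_n|\}\ \ge\ n|S^n|^{1/n}|\partial\Omega|^{\frac{n-1}n}.$$
*In particular, Minkowski's inequality $r_0\le r_1$ holds for every 2-convex domain.*

By Cauchy–Schwarz, a mean-convex domain with $r_0\le r_1$ has Helfrich energy $\int(H-H_0)^2$ at least that of the sphere of equal area, for every $H_0\le n/r_0$. So Theorems B and C give higher-dimensional versions of the rigidity in [RR].

I do not prove (1) for $l\ge0$ in full generality. In particular, Minkowski's inequality for all mean-convex domains remains open when $n\ge3$.

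### Method

The flow used by Guan and Li needs a star-shaped initial hypersurface. But every domain is a horizontal slice of a star-shaped domain in one more dimension. We stretch that domain vertically, replace it by a $k$-convex hull, and run the smooth flow there. A refinement of Newton's inequality recovers the sharp constant of the original dimension, up to a term that is essentially a divergence.

The long extra direction is in the spirit of elliptic regularization [HI], but no weak flow is needed. Theorem C is proved separately, by optimal transport.

## 2. Notation and cited tools

Fix $1\le k\le n-1$ and put $m=n-k$. In Sections 2–6 we work in $\mathbb R^{n+2}$, with points $y=(x,z)\in\mathbb R^{n+1}\times\mathbb R$. The constants $c_j$ keep their meaning from Section 1. *Star-shaped* means that the boundary is a smooth radial graph about the origin, so that $y\cdot\nu>0$.

On a closed hypersurface let $A=D\nu$. The Newton tensors are $T_{-1}=0$ and $T_j=\sigma_jI-T_{j-1}A$. They are divergence free, and
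$$\operatorname{tr}T_j=(n+1-j)\sigma_j,\qquad \operatorname{tr}(T_{j-1}A)=j\sigma_j,\qquad T_j(v,v)=\sigma_j(A|_{v^\perp})\quad(|v|=1).$$
On $\Gamma_k$ the tensors $T_0,\dots,T_{k-1}$ are positive definite, so $|T_j|\le C\sigma_j$ for $j<k$. Adding a nonnegative matrix to $A$ preserves $\Gamma_k$ and decreases neither $\sigma_k$ nor $\sigma_k/\sigma_{k-1}$.

For a vector field $Y$ along the hypersurface, integrating $\operatorname{div}(T_{j-1}Y^\top)$ gives
$$j\int\sigma_j\,Y\cdot\nu=\int T_{j-1}:DY.\tag{2}$$
Under a motion with normal speed $f$ we have $\partial_tA=-\nabla^2f-fA^2$. Hence, for a fixed ambient function $W$,
$$\frac d{dt}\int W\sigma_j=\int f\Big[(j+1)\big(W\sigma_{j+1}+\sigma_j\,\partial_\nu W\big)-T_{j-1}:D^2W\Big].\tag{3}$$

We use two existence theorems.

**Prescribed curvature** [CNS]. Let $\Psi>0$ be smooth on an annulus $\{\rho_1\le|y|\le\rho_2\}$ with $\rho_1<1<\rho_2$, and nonincreasing along rays from the origin. Assume $\Psi\ge\binom{n+1}k$ on the inner sphere and $\Psi\le\binom{n+1}k$ on the outer sphere. Then there is a star-shaped, strictly $k$-convex domain whose boundary lies in the annulus and satisfies $\sigma_k=|y|^{-k}\Psi(y)$.

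**Inverse curvature flow** [Ge, U]. The outward flow with speed $\sigma_{k-1}/\sigma_k$, started from a star-shaped, strictly $k$-convex domain, exists smoothly for all time and preserves both properties.

## 3. A refinement of Newton's inequality

**Lemma 1.** *Let $\beta=\frac{km}{(k+1)(m+1)}$. There is a constant $b=b(n,k)$ such that every symmetric $(n+1)\times(n+1)$ matrix $A$ with $\sigma_k>0$, and every unit vector $v$, satisfy*
$$\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k}\le\beta\sigma_k+b\,(T_{k-1}A)(v,v).$$

Here $\beta$ is Newton's constant for $n$ variables, although $A$ has $n+1$ eigenvalues.

*Proof.* Write $C_j=\binom nj$, with $C_{-1}=0$. Then $\beta=C_{k+1}C_{k-1}/C_k^2$. Put
$$\gamma=C_kC_{k-2}/C_{k-1}^2,\qquad b=1-2\beta+\beta\gamma.$$
Both $\beta$ and $\gamma$ lie in $[0,1)$.

It suffices to treat an eigenvector $v$ of $A$, say with eigenvalue $t$. Let $a_j$ be the elementary symmetric functions of the other $n$ eigenvalues. Then $\sigma_j=a_j+ta_{j-1}$ and $(T_{k-1}A)(v,v)=ta_{k-1}$. Expanding gives
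$$\beta\sigma_k^2+b\,ta_{k-1}\sigma_k-\sigma_{k+1}\sigma_{k-1}=d_0+d_1t+d_2t^2+(1-\beta)(1-\gamma)a_{k-1}^2t^2,$$
where
$$d_0=\beta a_k^2-a_{k+1}a_{k-1},\quad d_1=\beta\gamma a_ka_{k-1}-a_{k+1}a_{k-2},\quad d_2=\gamma a_{k-1}^2-a_ka_{k-2}.$$
Newton's inequalities give $d_0,d_2\ge0$. If $k=1$, then $d_1=d_2=0$ and we are done.

If $k\ge2$, put $q_j=a_j/C_j$. By Rolle's theorem, the cubic $q_{k-2}s^3+3q_{k-1}s^2+3q_ks+q_{k+1}$ has only real roots. So its discriminant is nonnegative (see [Ro]):
$$(q_kq_{k-1}-q_{k+1}q_{k-2})^2\le4(q_k^2-q_{k+1}q_{k-1})(q_{k-1}^2-q_kq_{k-2}).$$
This says $d_1^2\le4\beta\gamma\,d_0d_2$. Hence $d_0+d_1t+d_2t^2\ge0$. ∎

## 4. An approximate k-convex hull

**Lemma 2.** *Let $D\subset\mathbb R^{n+2}$ be star-shaped. There are uniformly bounded, star-shaped, strictly $k$-convex domains $E_\varepsilon\supset D$ such that*
$$\limsup_{\varepsilon\to0}\int_{\partial E_\varepsilon}\varphi(y,\nu)\,\sigma_k\le\int_{\partial D}\varphi(y,\nu)\,\sigma_k^+$$
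*for every continuous $\varphi\ge0$. Any open convex set containing $\overline D$ contains $E_\varepsilon$ for small $\varepsilon$.*

*Proof.* Write $\partial D=\{e^{u_0(\theta)}\theta:\theta\in S^{n+1}\}$, and let $\psi(\theta)$ be the value of $|y|^k\sigma_k^+$ there. For $0<\varepsilon<1$ choose a smooth $\psi_\varepsilon$ with $\psi\le\psi_\varepsilon\le\psi+\varepsilon$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. With $\theta=y/|y|$ and $v=\log|y|-u_0(\theta)$, define
$$\Psi=\varepsilon+\psi_\varepsilon(\theta)\,\chi(v/\varepsilon)+\binom{n+1}k\chi(v+2).$$
The prescribed curvature theorem applies on an annulus independent of $\varepsilon$. Let $E_\varepsilon$ be the resulting domain, with radial function $e^u$. On its boundary, $v=u-u_0$.

*Containment.* Suppose that $v$ has a negative minimum at $\theta$. Then $e^{v(\theta)}D$ touches $\partial E_\varepsilon$ from inside. At the contact point its second fundamental form is at least that of $\partial E_\varepsilon$, so it lies in $\Gamma_k$. It follows that $\psi(\theta)\ge\Psi\ge\varepsilon+\psi(\theta)$, which is impossible. Thus $v\ge0$ and $E_\varepsilon\supset D$.

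*The integral bound.* Put $Z(p)=p/\sqrt{1+|p|^2}$. Since $H>0$ on $\partial E_\varepsilon$, we have $\operatorname{div}Z(\nabla u)\le n+1$. Hence
$$\operatorname{div}\big(Z(\nabla u)-Z(\nabla u_0)\big)\le C,$$
with $C$ independent of $\varepsilon$. Multiply by $(t-v)_+$, which takes values in $[0,t]$, and integrate by parts. As $\nabla u_0$ is bounded, this gives
$$c\int_{\{v<t\}}\min\{|\nabla v|,|\nabla v|^2\}\le\int_{\{v<t\}}\nabla v\cdot\big(Z(\nabla u)-Z(\nabla u_0)\big)\le Ct.$$
A large fixed $t$ shows that $\int|\nabla u|\le C$. The choice $t=\varepsilon$ shows that $\int_{\{v<\varepsilon\}}|\nabla v|\to0$. By the equation,
$$\int_{\partial E_\varepsilon}\varphi\,\sigma_k\le C\varepsilon+\int_{\{v<\varepsilon\}}\varphi\,\psi\,e^{(n+1-k)u}\sqrt{1+|\nabla u|^2}\,d\theta.$$
The last integrand is a nonnegative continuous function of $(\theta,v,\nabla v)$, with linear growth in $\nabla v$. Also $(v,\nabla v)\mathbf 1_{\{v<\varepsilon\}}\to0$ in $L^\infty\times L^1$. So the upper limit is at most the integral over $S^{n+1}$ with $u=u_0$, which is $\int_{\partial D}\varphi\,\sigma_k^+$.

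*Convex supersets.* Let $B$ be an open ball containing $\overline D$. At a point of $\overline{E_\varepsilon}$ farthest from the centre of $B$, we have $\sigma_k\ge c>0$. Outside $B$ the equation gives $\sigma_k\le C\varepsilon$ for small $\varepsilon$. Thus $E_\varepsilon\subset B$ for small $\varepsilon$. Every open convex neighbourhood of $\overline D$ contains a finite intersection of such balls. ∎

## 5. Long star-shaped hypersurfaces

A *long family* is a sequence of star-shaped, strictly $k$-convex domains $E=E_L\subset\mathbb R^{n+2}$, indexed by $L\to\infty$, such that
$$E_L\subset\{|x|\le R_0\},\qquad\int_{\partial E_L}\sigma_k\le C_0L.$$
A *weight* is a nonnegative function $w\in C_c^\infty((\frac12,1))$. In integrals, $w$ and $w'$ are evaluated at $z/L$. Put
$$Q_j=\frac1{c_jL}\int_{\partial E}w\,\sigma_j\quad(0\le j\le k),\qquad Q_{-1}=\frac1{|B^{n+1}|L}\int_Ew.$$
Let $e_z$ be the vertical unit vector, $\nu_z=\nu\cdot e_z$, and $\tau=e_z^\top$. Then $|\tau|^2=1-\nu_z^2$ and $\nabla\nu_z=A\tau$. We identify $x$ with $(x,0)$. Constants in this section depend only on $n$, $R_0$, $C_0$ and $w$.

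**Lemma 3.** *For a long family and $0\le j\le k$:*

* (a) $|E|+\int\sigma_j=O(L)$.
* (b) $\int w\,\sigma_j|\nu_z|=O(1)$, *and* $\nu_z\ge-2R_0/L$ *where* $z\ge L/2$.
* (c) $\int w\,(T_{j-1}A)(\tau,\tau)=O(1)$ *and* $\int w\,T_j(\tau,\tau)=\int w\,\sigma_j+O(1)$.
* (d) $\frac1{c_jL}\int w\,\sigma_j\,x\cdot\nu=Q_{j-1}+O(1/L)$.

*Proof.* (a) Formula (2) with $Y=\nu_ze_z$ gives $\int(T_{j-1}A)(\tau,\tau)=j\int\sigma_j\nu_z^2\ge0$. Hence $\int T_j(\tau,\tau)\le\int\sigma_j$. For $j\ge1$, formula (2) with $Y=x$ then gives
$$jR_0\int\sigma_j\ge\int\big(\operatorname{tr}T_{j-1}-T_{j-1}(\tau,\tau)\big)\ge(n+1-j)\int\sigma_{j-1}.$$
Use this downwards from $j=k$. Finally, $(n+1)|E|=\int x\cdot\nu\le R_0|\partial E|$.

(b) We have $z\nu_z=y\cdot\nu-x\cdot\nu$ and $y\cdot\nu>0$. Where $z\ge L/2$, this gives the stated lower bound and also $|\nu_z|\le2(y\cdot\nu+R_0)/L$. By (2), $\int\sigma_j\,y\cdot\nu$ is a constant multiple of $\int\sigma_{j-1}$, or of $|E|$ if $j=0$. Now apply (a).

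(c) Formula (2) with $Y=w\nu_ze_z$ reads
$$\int w\,(T_{j-1}A)(\tau,\tau)=j\int w\,\sigma_j\nu_z^2-\frac1L\int w'\nu_z\,T_{j-1}(\tau,\tau).$$
The right side is $O(1)$ by (a) and (b). The second claim follows from $T_j(\tau,\tau)=(1-\nu_z^2)\sigma_j-(T_{j-1}A)(\tau,\tau)$.

(d) For $j=0$ this is the divergence theorem. For $j\ge1$, formula (2) with $Y=wx$ and part (c) give
$$j\int w\,\sigma_j\,x\cdot\nu=(n+1-j)\int w\,\sigma_{j-1}+O(1).$$
It remains to note that $jc_j=(n+1-j)c_{j-1}$. ∎

**Lemma 4.** *For almost every $z$, the slice $E^z=\{x:(x,z)\in E\}$ is empty or is a $(k-1)$-convex domain. For $0\le j\le k-1$,*
$$I_j(w):=\int w\Big(\int_{\partial E^z}\sigma_j\Big)dz\le\int_{\partial E}w\,\sigma_j+O(1).$$

*Proof.* At a regular height, $\partial E^z$ has second fundamental form $|\tau|^{-1}A|_{\tau^\perp}$. Its $j$-th symmetric function is $|\tau|^{-j-2}T_j(\tau,\tau)>0$. This and Sard's theorem prove the first claim. The coarea formula gives
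$$I_j(w)=\int_{\{\tau\ne0\}}w\,|\tau|^{-j-1}T_j(\tau,\tau).$$

The bound is immediate for $j=0$. We proceed by induction on $j$, for all weights at once. Apply (2) to $Y=w(|\tau|^2+\varepsilon)^{-j/2}e_z$. Since $\nabla|\tau|^2=-2\nu_zA\tau$, the result is
$$j\int w\,\nu_z\,\Theta_\varepsilon=\frac1L\int w'\,\frac{T_{j-1}(\tau,\tau)}{(|\tau|^2+\varepsilon)^{j/2}},\qquad\Theta_\varepsilon:=\frac{T_j(\tau,\tau)+\varepsilon\sigma_j}{(|\tau|^2+\varepsilon)^{j/2+1}}\ge0.$$
Choose a weight $\tilde w\ge|w'|$. The right side is at most $I_{j-1}(\tilde w)/L$, which is $O(1)$ by induction.

Where $w>0$ and $\nu_z<0$, Lemma 3(b) gives $|\nu_z|\le2R_0/L$. There $\Theta_\varepsilon\le C\sigma_j$ for large $L$, so this region contributes $O(1)$ to the left side. Hence $\int w|\nu_z|\Theta_\varepsilon\le C$, uniformly in $\varepsilon$. By Fatou's lemma,
$$\int_{\{\tau\ne0\}}w\,|\nu_z|\,|\tau|^{-j-2}T_j(\tau,\tau)\le C.$$
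Finally, $|\tau|^{-j-1}\le1+(j+1)|\nu_z||\tau|^{-j-2}$. So $I_j(w)\le\int w\,T_j(\tau,\tau)+C$, and Lemma 3(c) completes the induction. ∎

## 6. The sharp inequality on long families

**Proposition 5.** *Let $(E_L)$ be a long family and $I\subset(\frac12,1)$ an open interval. Suppose there are $x_0$ and $\varrho>0$ such that $E_L$ contains the ball of radius $\varrho$ about $(x_0,sL)$ for all $s\in I$. Let $0<\eta<1$. Then there is a weight $w$ supported in $I$, with $\int w(s)\,ds=1$, such that along a subsequence*
$$\lim Q_k^{\,m+1}\ge\eta\,\lim Q_{k-1}^{\,m}.$$

*Proof.* Evolve $E_L$ with speed
$$f=\frac{m+1}k\,\frac{\sigma_{k-1}}{\sigma_k},$$
and call the result $E_{L,t}$. We work on an interval $[0,t_1]$, where $t_1$ is chosen in Step 3 independently of $L$. Constants may depend on $t_1$.

A cylinder $S^n_r\times\mathbb R$ has $f=r$, and a sphere $S^{n+1}_r$ has $f=\frac{m+1}{m+2}r$. By the maximum principle, $E_{L,t}$ lies in $\{|x|\le R_0e^t\}$. It also contains the balls of radius $\varrho e^{t/2}$ about the points $(x_0,sL)$, $s\in I$.

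**Step 1: monotonicity.** This localizes the computation of [GL]. Formula (3) with $W=1$, together with Newton's inequality $\sigma_{k+1}\sigma_{k-1}\le\sigma_k^2$, gives $\frac d{dt}\int\sigma_k\le C\int\sigma_k$. So $(E_{L,t})$ is a long family, with constants uniform in $t\le t_1$.

For $0\le j\le k$, the integral $\int_0^{t_1}\!\int f\sigma_j$ is a constant multiple of the increase of $\int\sigma_{j-1}$, or of the volume if $j=0$. It is therefore $O(L)$.

Now take $W=w(z/L)$ in (3), with $j=k-1$ or $j=k$. The terms containing derivatives of $W$ are bounded by $CL^{-1}\int f(\sigma_j+\sigma_{j-1})$, where $\sigma_{-1}=0$. Their time integrals are $O(1)$.

For $j=k-1$ the main term is $k\int wf\sigma_k=(m+1)\int w\sigma_{k-1}$.

For $j=k$, add $|\tau|^2$ times Lemma 1 (with $v=\tau/|\tau|$) to $\nu_z^2$ times Newton's inequality. This gives
$$\frac{\sigma_{k+1}\sigma_{k-1}}{\sigma_k}\le\beta\sigma_k+b\,(T_{k-1}A)(\tau,\tau)+\nu_z^2\sigma_k.$$
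By Lemma 3(b) and (c), the main term satisfies
$$(k+1)\int wf\sigma_{k+1}\le m\int w\sigma_k+O(1).$$
Integrating in time, we obtain for each fixed weight
$$Q_k(t_1)\le e^{mt_1}Q_k(0)+O(1/L),\qquad Q_{k-1}(t_1)=e^{(m+1)t_1}Q_{k-1}(0)+O(1/L).\tag{4}$$

**Step 2: the slices become round.** We use Alexandrov reflection, as in [CG], to prove
$$(x,z)\in E_{L,t},\quad|x'|<|x|-2R_0\quad\Longrightarrow\quad(x',z)\in\overline{E_{L,t}}.\tag{5}$$
Fix $L$; constants in this step may depend on it. Let $P=\{x\cdot\theta\ge h\}$, with $|\theta|=1$ and $h>R_0$. Let $E_t'$ be the mirror image of $E_t=E_{L,t}$ in $\partial P$. Let $d(t)$ be the maximum of $\operatorname{dist}(\cdot,E'_t)$ on $\overline{E_t}\cap P$, or $0$ if that set is empty. The distance vanishes on $\overline{E_t}\cap\partial P$, so $d$ is continuous, and $d(0)=0$.

Suppose that $d(t)=\varepsilon e^{\Lambda t}$ for a first time $t\le t_1$, where $\varepsilon>0$ is small. The maximum is attained at a point $y$ in the interior of $P$. The distance function is smooth near $y$ and has unit gradient, so $y\in\partial E_t$.

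Let $y'\in\partial E'_t$ be the point nearest to $y$. The outer normals at $y$ and $y'$ agree, and $A(y)\ge A(y')-Cd(t)I$. The curvatures stay in a compact subset of $\Gamma_k$, so $f(y)-f(y')\le Cd(t)$. But $f(y)-f(y')$ is the time derivative of the distance along the flow line through $y$. At a first time this derivative is at least $\Lambda d(t)$, which is a contradiction if $\Lambda>C$.

Hence $d\equiv0$, that is, $\overline{E_t}\cap P\subset\overline{E_t'}$. To obtain (5), let $\partial P$ be the perpendicular bisector of $(x,z)$ and $(x',z)$. This is allowed because
$$h=\frac{|x|^2-|x'|^2}{2|x-x'|}\ge\frac{|x|-|x'|}2>R_0.$$

**Step 3: the estimate at time $t_1$.** Put $R_1=2R_0+1$, and choose $t_1$ so that
$$\big(1-R_1\varrho^{-1}e^{-t_1/2}\big)_+^{\,n+1}\ge\eta.$$
Let $\rho_L(s)=\sup\{|x|:(x,sL)\in E_{L,t_1}\}$. By star-shapedness, $\rho_L(s)/s$ is nonincreasing. So the total variation of $\rho_L$ on $I$ is bounded independently of $L$.

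Divide $I$ into a sufficiently large, fixed number of open subintervals. After passing to a subsequence, there is one of them, $J$, on which every $\rho_L$ oscillates by at most $1$. Fix a weight $w$ supported in $J$ with integral $1$. Pass to a further subsequence along which $\sup_J\rho_L$ converges to some $\rho$, and all $Q_j(0)$ and $Q_j(t_1)$ converge. Then $\rho\ge\varrho e^{t_1/2}$.

Write $\bar Q_j=\lim Q_j(t_1)$. By (5),
$$\bar Q_{-1}\ge(\rho-R_1)^{n+1}\ge\eta\rho^{n+1}.$$
By Lemma 3(d), $\bar Q_{j-1}\le\rho\,\bar Q_j$ for $0\le j\le k$. Therefore $\bar Q_k\ge\eta\rho^m$ and $\bar Q_k\ge\bar Q_{k-1}/\rho$. Together these give $\bar Q_k^{\,m+1}\ge\eta\,\bar Q_{k-1}^{\,m}$. Insert (4). The factors $e^{m(m+1)t_1}$ cancel, and the proposition follows. ∎

## 7. Proofs of Theorems A and B

**Proposition 6.** *For every domain $\Omega\subset\mathbb R^{n+1}$ there is a number $a\ge r^*_{k-1}(\Omega)$ such that*
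$$\frac1{c_k}\int_{\partial\Omega}\sigma_k^+\,(1-\lambda\,x\cdot\nu)_+\ \ge\ a^m-\lambda a^{m+1}\qquad\text{for all }\lambda\ge0.\tag{6}$$

*Proof.* **The star-shaped lift.** Choose a smooth positive Morse function $g$ on $\mathbb R^{n+1}$ such that $\Omega=\{g<1\}$, the value $1$ is regular, and $g=\sqrt{1+|x|^2}$ outside a compact set. Define
$$\Phi(x,z)=z\,g(x/z)\quad(z>0),\qquad\Phi(x,z)=|(x,z)|\quad(z\le0).$$
Away from the origin, $\Phi$ is smooth, positive and homogeneous of degree one. Put $\Phi_L(x,z)=\Phi(x,z/L)$. The domains $G_L=\{\Phi_L<1\}$ are star-shaped, and their closures lie in a fixed cylinder $\{|x|<R_0\}$.

For $0<s<1$, the slice of $G_L$ at height $sL$ is
$$\Omega_s=s\,\{g<1/s\}\supset s\overline\Omega.$$
As $s\uparrow1$, these slices converge smoothly to $\Omega$.

On $\partial G_L$ we have $|A|\le C/|D\Phi_L|$. The stretching map $\partial G_1\to\partial G_L$ has area factor $L|D\Phi_L|/|D\Phi|$. Therefore
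$$\int_{\partial G_L}\sigma_k^+\le CL\int_{\partial G_1}|D_x\Phi|^{1-k}\le CL.$$
The middle integral is finite for the following reason. The zeros of $D_x\Phi$ on $\partial G_1$ correspond to the critical points of $g$ and to the south pole. They are nondegenerate, and $k-1<n+1$.

**The hull.** Apply Lemma 2 to each $G_L$. By the Arzelà–Ascoli theorem, we can choose one of the resulting domains $E_L$ so that $G_L\subset E_L\subset\{|x|<R_0\}$ and
$$\int_{\partial E_L}\varphi\,\sigma_k\le\int_{\partial G_L}\varphi\,\sigma_k^++1\tag{7}$$
for all 1-Lipschitz functions $\varphi(y,\nu)$ with values in $[0,1]$. In particular, $(E_L)$ is a long family.

Let $I=(1-\delta,1)$ with $\delta$ small. The ball hypothesis of Proposition 5 holds, because $G_1$ contains a neighbourhood of $(x_0,1)$ for any $x_0\in\Omega$. Given $\eta<1$, take the weight and subsequence from that proposition. Define $a$ by $a^{m+1}=\lim Q_{k-1}$.

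For almost every $s\in I$, the slice of $E_L$ at height $sL$ is a $(k-1)$-convex domain containing $s\overline\Omega$. So Lemma 4 gives
$$a\ge(1-\delta)\,r_{k-1}^*(\Omega).$$

**Return to $\Omega$.** Proposition 5, Lemma 3(d) and (7) give, for every $\lambda\ge0$,
$$\eta^{\frac1{m+1}}a^m-\lambda a^{m+1}\le\lim\frac1{c_kL}\int_{\partial E_L}w\,\sigma_k(1-\lambda x\cdot\nu)\le\limsup\frac1{c_kL}\int_{\partial G_L}w\,\sigma_k^+(1-\lambda x\cdot\nu)_+.$$
At heights $sL$ with $s\in I$, the normal and second fundamental form of $\partial G_L$ converge uniformly to those of $\partial\Omega_s\times\mathbb R$. Since $\sigma_k^+$ is continuous, the last expression equals
$$\frac1{c_k}\int w(s)\int_{\partial\Omega_s}\sigma_k^+(1-\lambda x\cdot\nu)_+\;ds.$$
Now let $\delta\to0$ and $\eta\to1$. The numbers $a$ do not depend on $\lambda$, and they stay bounded by the case $\lambda=0$. Any limit point satisfies (6). ∎

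**Proof of Theorem A.** Taking $\lambda=0$ in (6) gives $r^*_{k-1}(\Omega)\le r_k(\Omega)$, for every domain and every $k$. If $1\le j\le n-1$ and $U\supset\overline\Omega$ is $j$-convex, it follows that
$$r^*_{j-1}(\Omega)\le r^*_{j-1}(U)\le r_j(U).$$
Hence $r^*_{j-1}(\Omega)\le r^*_j(\Omega)$. The isoperimetric inequality gives $r_{-1}\le r_0^*$.

For the quantitative statement, recall that $\alpha(\Omega)$ is the infimum of $|\Omega\triangle B|/|\Omega|$ over balls $B$ with $|B|=|\Omega|$. Normalize $r_{-1}(\Omega)=1$, and let $U\supset\overline\Omega$ have volume $(1+t)|\Omega|$. The quantitative isoperimetric inequality [FMP] states that $r_0(U)\ge(1+c\,\alpha(U)^2)\,r_{-1}(U)$, and here $r_{-1}(U)=(1+t)^{1/(n+1)}$. Also
$$\alpha(\Omega)\le\min\{2,\ (1+t)\alpha(U)+2t\}.$$
Treating $t\le1$ and $t\ge1$ separately, we obtain $r_0(U)\ge1+c(n)\alpha(\Omega)^2$. Taking the infimum over $U$ proves the estimate, and with it the equality case. ∎

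**Proof of Theorem B.** The argument compares a domain with its hull through the dilation identity, as [FM, LW] do for $n=2$ and $k=1$.

Centre $B_R$ at the origin. Since $(1-1/n)^{n+1}<1/e$, the hypothesis implies
$$r_{-1}(\Omega)>(1-1/n)R.\tag{8}$$
We use only (8). A $k$-convex domain is $j$-convex for $j\le k$, so for part 1 it suffices to prove $r_{k-1}\le r_k$.

Let $a$ be as in Proposition 6. If $a\ge r_{k-1}$, take $\lambda=0$ in (6). Otherwise take $\lambda=1/R$, so that $1-\lambda x\cdot\nu\ge0$. Minkowski's formula $c_k^{-1}\int\sigma_k\,x\cdot\nu=c_{k-1}^{-1}\int\sigma_{k-1}$ turns (6) into
$$r_k^m-r_{k-1}^{m+1}/R\ \ge\ a^m-a^{m+1}/R.$$
The function $t^m-t^{m+1}/R$ decreases for $t\ge\frac m{m+1}R$. By Theorem A and (8),
$$r_{k-1}>a\ge r_{-1}>\tfrac m{m+1}R.$$
So the right side is at least $r_{k-1}^m-r_{k-1}^{m+1}/R$, and $r_k\ge r_{k-1}$.

Part 2 follows by the same argument with $k=1$ and with $c_1^{-1}\int|H|$ in place of $r_1^{n-1}$. One uses
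$$|H|-H\,x\cdot\nu/R\ge\sigma_1^+(1-x\cdot\nu/R).$$

For the equality case in part 1 we follow [GL]. The case $r_{-1}=r_0$ is classical. Suppose $r_{k-1}=r_k=r$, and put $H_j=\sigma_j/\binom nj$. Small variations supported in $\{\sigma_k>0\}$ preserve $k$-convexity, and they preserve (8) after slightly enlarging $R$. The first variation of $r_k-r_{k-1}$ therefore vanishes on this set, which gives $H_{k+1}=H_k/r$.

By Newton's inequalities, $H_j/H_{j-1}\ge1/r$ there for all $1\le j\le k$. Thus $H_k\ge r^{-k}$, and $\{\sigma_k>0\}$ is both open and closed. It meets every boundary component, at a point farthest from the origin. So it is all of $\partial\Omega$.

Since $\int H_k=\int H_{k-1}/r$, we get $H_k=H_{k-1}/r$ everywhere. Equality then holds in Newton's inequality, so every component is a sphere of radius $r$. As $r_k=r$, there is only one component. ∎

## 8. Proof of Theorem C

We transport the area measure of $\Sigma=\partial\Omega$ to the sphere. Optimal transport was applied to such inequalities in [CW2, Q, BE]. Scale so that $|\Sigma|=|S^n|$, and put $M=\max\{|H|,|\kappa_1|,\dots,|\kappa_n|\}$. We must show that $\int_\Sigma M\ge n|\Sigma|$.

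By Kantorovich duality there is a continuous function $h$ on $S^n$ with the following property. Set
$$u(x)=\max_{\xi\in S^n}\big(x\cdot\xi-h(\xi)\big)\qquad(x\in\Sigma),$$
and let $\mathcal S(x)$ be the set of maximizers. Then some coupling of the two area measures is concentrated on $\{\xi\in\mathcal S(x)\}$. Consequently
$$|Z|\le|\mathcal S(Z)|\quad\text{for every $\sigma$-compact }Z\subset\Sigma.\tag{9}$$
Also, $(x-y)\cdot(\xi-\zeta)\ge0$ whenever $\xi\in\mathcal S(x)$ and $\zeta\in\mathcal S(y)$.

The function $u$ is semiconvex and $|\nabla u|\le1$. Write $|\nabla u|=\sin\theta$ with $0\le\theta\le\pi/2$, and put $c=\cos\theta$. Let $v$ be a unit tangent vector with $\nabla u=\sin\theta\,v$.

At a point where $u$ is twice differentiable, the only possible maximizers are $\xi_\pm=\nabla u\pm c\nu$. Call a sign *active* if $\xi_\pm\in\mathcal S(x)$. For an active sign,
$$B_\pm:=\nabla^2u\pm cA\ge0.$$
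Where $c>0$, the Jacobian of $\xi_\pm$ is $J_\pm=|\det B_\pm|/c$. Where $c=0$, we have $\nabla^2u\,v=0$ almost everywhere, and the common Jacobian is $|A(v,v)|\det(\nabla^2u|_{v^\perp})$.

**Step 1: almost everywhere, some active sign has $J_\pm\ge(1+c)/2$.**

Up to a null set, $\Sigma$ is a countable union of compact sets on which $\xi_\pm$ are Lipschitz, the active signs are fixed, and $c$ is either zero or bounded away from zero. Where $\mathcal S(x)$ is a single point, (9) and the area formula show that the active Jacobian is at least $1$.

Now let $Z$ be such a compact set on which $c>0$ and both signs are active. Put
$$Z'=\Sigma\cap\{x+t\xi_-(x):x\in Z,\ t>0\}.$$
Each of these rays enters $\Omega$, so it meets $\Sigma$ again. If $x'=x+t\xi_-(x)\in Z'$, monotonicity forces $\mathcal S(x')=\{\xi_-(x)\}$. Thus $Z'$ is disjoint from $Z$, and (9) gives
$$|Z|+|Z'|\le\int_Z(J_++J_-).\tag{10}$$

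To bound $|Z'|$ from below, take two of its points $x'=x+t\xi$ and $y'=y+t'\zeta$, where $\xi=\xi_-(x)$ and $\zeta=\xi_-(y)$. Let $\Pi$ be the orthogonal projection onto $\zeta^\perp$. Then $\Pi(x'-y')=\Pi(x-y)+t\,\Pi(\xi-\zeta)$. By monotonicity,
$$\Pi(x-y)\cdot\Pi(\xi-\zeta)\ge-\tfrac12|x-y|\,|\xi-\zeta|^2.$$
Hence $|x'-y'|^2\ge|\Pi(x-y)|^2-C|x-y|^3$.

Replace $Z$ by its intersection with a small closed ball about $x_0\in Z$, and let $\Pi_0$ be the projection onto $\xi_-(x_0)^\perp$. The last estimate shows that $x'\mapsto\Pi_0x$ is a $(1+o(1))$-Lipschitz map of $Z'$ onto $\Pi_0Z$, as the ball shrinks. So $|Z'|\ge(c(x_0)-o(1))|Z|$. Lebesgue differentiation in (10) gives $J_++J_-\ge1+c$, which completes Step 1.

**Step 2: a pointwise inequality.** Let $F(p)=p\arcsin|p|/|p|$. Where $c>0$, the matrix $N=DF(\nabla u)$ has eigenvalue $1/c$ on $v$ and eigenvalue $\theta/\sin\theta$ on $v^\perp$. Therefore
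$$c\,N:A=(\theta\cot\theta)H+(1-\theta\cot\theta)A(v,v).$$
This is a convex combination, so its absolute value is at most $M$. For the sign given by Step 1, the arithmetic–geometric mean inequality yields
$$N:\nabla^2u+M\ \ge\ N:B_\pm\ \ge\ n\Big[\Big(\frac\theta{\sin\theta}\Big)^{n-1}\frac{1+c}2\Big]^{1/n}\ \ge\ n.\tag{11}$$
The last step uses $n\ge3$ and the identity
$$\Big(\frac\theta{\sin\theta}\Big)^2\,\frac{1+\cos\theta}2=\Big(\frac{\theta/2}{\sin(\theta/2)}\Big)^2.$$
Where $c=0$, interpret $N:\nabla^2u$ as $\lim_{\mu\uparrow1}DF(\mu\nabla u):\nabla^2u=\frac\pi2\Delta u$. There the same mean inequality gives
$$\tfrac\pi2\Delta u+M\ge\Delta u+|A(v,v)|\ge nJ_\pm^{1/n}\ge n.$$
So $N:\nabla^2u+M\ge n$ almost everywhere on $\Sigma$.

**Step 3: integration.** Mollifying in charts gives smooth functions $u_i$ with $\nabla^2u_i\ge-C$ and $|\nabla u_i|\le1+o(1)$. Their first and second derivatives converge almost everywhere to those of $u$.

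Fix $0<\mu<1$. For large $i$, the divergence of $F(\mu\nabla u_i)$ integrates to zero. By Fatou's lemma,
$$\int_\Sigma DF(\mu\nabla u):\nabla^2u\le0.$$
This integrand is bounded below independently of $\mu$, because some $B_\pm$ is nonnegative and $c\,DF(\mu\nabla u)$ is bounded. Letting $\mu\uparrow1$, Fatou's lemma gives $\int N:\nabla^2u\le0$. With Step 2, this proves $\int_\Sigma M\ge n|\Sigma|$.

Finally, on a 2-convex domain $H\ge0$ and $|A|^2=H^2-2\sigma_2\le H^2$, so $M=H$. ∎
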